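\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bV}{\mathbb V}
\newcommand{\bU}{\mathbb U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\trAd}{\operatorname{tr}\operatorname{Ad}}
\numberwithin{equation}{section}

\begin{document}

\title[Profinite rigidity of lattices in $\Sp(n,1)$]{Galois conjugation and profinite rigidity of lattices in $\Sp(n,1)$}
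\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\ge 2$ the group $\Sp(n,1)$ contains arbitrarily many pairwise non-commensurable cocompact lattices with isomorphic profinite completions. Moreover, every cocompact lattice has a subgroup of finite index which is not profinitely rigid. No hypothesis on the congruence subgroup problem is needed. The main step is to realize the fundamental group of a quaternionic hyperbolic manifold as that of a diagram of unitary Shimura varieties, which can then be conjugated by an automorphism of $\C$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finitely generated residually finite group $\Gamma$ is \emph{profinitely rigid} if it is determined, among such groups, by its profinite completion $\widehat\Gamma$. Which lattices in simple Lie groups have this property is a basic question, see Reid's survey \cite{Rei}. In higher rank, the congruence subgroup property often shows that $\widehat\Gamma$ forgets the real places, and this gives many lattices with the same completion (\cite{Aka}, \cite{KK}). In rank one the picture is mixed. Bridson, McReynolds, Reid and Spitler found profinitely rigid lattices in $\mathrm{PSL}_2(\C)$ (\cite{BMRS}), and Liu proved that only finitely many hyperbolic $3$-manifolds of finite volume can share a profinite completion (\cite{Liu}). On the other hand, Stover showed that $\mathrm{PU}(n,1)$ contains non-commensurable lattices with isomorphic completions (\cite{Sto}). His examples, like those of Serre \cite{Ser} and of Milne and Suh \cite{MS}, come from Galois conjugate varieties. For $\Sp(n,1)$ neither method has been available: the congruence subgroup property is not known for any lattice, and quaternionic hyperbolic manifolds are not algebraic varieties. To our knowledge, no two non-isomorphic lattices in $\Sp(n,1)$ were known to have the same completion. In this paper we show that Galois conjugation nevertheless applies to these lattices, for all $n\ge2$.

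Let $F\neq\Q$ be a totally real field, and let $B$ be a totally definite quaternion algebra over $F$. For a real place $v$ of $F$, choose $a_v\in F$ which is negative at $v$ and positive at the other real places. Let $V_v=B^{n+1}$ with the Hermitian form
\begin{equation}\label{eq:form}
\langle x,y\rangle=a_v\bar x_0y_0+\bar x_1y_1+\dots+\bar x_ny_n .
\end{equation}
Its isometry group $G_v$ is a simply connected $F$-group, which is $\Sp(n,1)$ at $v$ and compact at the other real places. We write $X_f=X\otimes_\Q\A_f$ for a $\Q$-vector space $X$. Since $a_v$ is a reduced norm from $B_f^\times$, the spaces $V_{v,f}$ are all isometric. We identify them with one space $\bV$, and denote its isometry group by $\Sp(\bV)$. For a compact open subgroup $K\subset\Sp(\bV)$, put
$$
\Gamma_v(K)=G_v(F)\cap K .
$$
This is a cocompact lattice in $\Sp(n,1)$. By strong approximation it is dense in $K$. So there is a surjection $\widehat{\Gamma_v(K)}\to K$, whose kernel is the congruence kernel of $G_v$. Our first result says that this extension is independent of $v$.

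\begin{theorem}\label{main1}
Let $n\ge2$, and let $v$ and $v'$ be real places of $F$. For every compact open subgroup $K\subset\Sp(\bV)$, there is an isomorphism
$$
\widehat{\Gamma_v(K)}\cong\widehat{\Gamma_{v'}(K)}
$$
which commutes with the projections to $K$. In particular, $G_v$ and $G_{v'}$ have isomorphic congruence kernels.
\end{theorem}

For $n\ge 2$, every lattice in $\Sp(n,1)$ is arithmetic by the work of Corlette \cite{Cor} and of Gromov and Schoen \cite{GS}. Hence every cocompact lattice is commensurable, up to conjugation, with some $\Gamma_v(K)$ (see \cite[Chapter 18]{Mor}). We obtain the following answer to the rigidity question.

\begin{theorem}\label{main2}
Let $n\ge2$.
\begin{enumerate}
\item For every $d$, there are $d$ torsion-free cocompact lattices in $\Sp(n,1)$ with isomorphic profinite completions, no two of which have isomorphic subgroups of finite index.
\item Every cocompact lattice in $\Sp(n,1)$ has a subgroup $\Lambda$ of finite index such that $\widehat\Lambda\cong\widehat{\Lambda'}$ for some cocompact lattice $\Lambda'\subset\Sp(n,1)$ not isomorphic to $\Lambda$.
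\end{enumerate}
\end{theorem}

To explain the proof, fix $V=V_v$ and a quadratic extension $E\subset B$ of $F$. It is a CM field. Write $B=E\oplus jE$, where $je=\bar ej$ for $e\in E$, and
\begin{equation}\label{eq:split}
\langle x,y\rangle=h(x,y)+j\,\omega(x,y).
\end{equation}
On the $E$-vector space $V$, the form $h$ is Hermitian and the form $\omega$ is symplectic. Call $x\in V$ \emph{negative} if $h(x,x)$ is negative at $v$. Let $\cP$ be the set of $\omega$-isotropic $E$-subspaces of $V$ which contain a negative vector, ordered by inclusion. Each $U\in\cP$ defines a complex ball in quaternionic hyperbolic space, and the quotient of this ball by its stabilizer in $\Gamma_v(K)$ is a projective variety. The following theorem shows that these varieties and the maps between them determine $\Gamma_v(K)$.

\begin{theorem}\label{main3}
For $n\ge2$, the order complex of $\cP$ is connected and simply connected.
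\end{theorem}

Theorem \ref{main3} is in the spirit of the amalgam presentations of Borovoi \cite{Bor} and of Phan theory \cite{BGHS}, where a group is recovered from a simply connected part of a building. We prove it by comparing $\cP$ with the twistor space of quaternionic hyperbolic space. We then assemble the ball quotients into a semi-simplicial scheme $\cS_\bullet$ with fundamental group $\Gamma_v(K)$ (see \cite{Sim} for local systems on simplicial varieties). Following Kudla and Rapoport \cite{KR} and Rapoport, Smithling and Zhang \cite{RSZ}, we describe its points by abelian varieties, using homomorphisms from a fixed CM abelian variety. In this description the Galois conjugates of $\cS_\bullet$ can be read off directly.

\begin{remark}
The hypothesis $n\ge2$ is used in Lemma \ref{lem:neighbors}. The non-cocompact lattices correspond to $F=\Q$, which has only one real place, and we prove nothing about them.
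\end{remark}

Section \ref{sect:prelim} contains the facts we need on Hermitian spaces and abelian varieties. Theorem \ref{main3} is proved in Section \ref{sect:poset}. In Section \ref{sect:moduli} we define $\cS_\bullet$ and classify its finite coverings. We prove Theorem \ref{main1} in Section \ref{sect:conj}, and deduce Theorem \ref{main2} in Section \ref{sect:rigidity}.

Throughout, $n\ge2$, and $\tau:E\to\C$ is an embedding which extends $v$. For an $E$-vector space $U$ we put $U_\tau=U\otimes_{E,\tau}\C$. Note that $U$ is dense in $U_\tau$. Hermitian forms are linear in the second variable. If $U$ is Hermitian, $D(U)\subset\mathbb P(U_\tau)$ denotes the open set of negative complex lines. A Hermitian space over $E$ or $B$ is \emph{totally positive} if it is positive definite at all real places of $F$.

\section{Preliminary}\label{sect:prelim}

\subsection{Hermitian spaces}

A Hermitian space of dimension $r\ge 1$ over $E$ or $B$ is \emph{of type $v$} if it has signature $(r-1,1)$ at $v$ and is positive definite at the other real places. If $U$ is of type $v$ over $E$, then $D(U)$ is a ball of dimension $r-1$.

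\begin{lemma}\label{lem:hasse}
Every Hermitian space over $B$ of type $v$ and dimension $n+1$ is isometric to $V$.
\end{lemma}

\begin{proof}
In an orthogonal basis, $n$ of the norms are totally positive and the remaining one has the same signs as $a_v$. By the Hasse--Schilling--Maass theorem, every totally positive element of $F$ is a reduced norm from $B$. So we can rescale the basis to obtain \eqref{eq:form}.
\end{proof}

Put $\beta=j^2$, which is a totally negative element of $F$. From \eqref{eq:split} we get
\begin{equation}\label{eq:j}
h(xj,y)=-\beta\,\omega(x,y),\qquad h(xj,yj)=-\beta\,\overline{h(x,y)} .
\end{equation}
The form $h$ has signature $(2n,2)$ on $V_\tau$. We call a subspace of $V_\tau$ \emph{Lorentzian} if $h$ is non-degenerate on it with exactly one negative square. An $E$-subspace $L\subset V$ is Lorentzian if $L_\tau$ is. A subspace of a Lorentzian space is Lorentzian as soon as it contains a negative vector.

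\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item If $L\subset V$ is a Lorentzian $E$-subspace, so is its $\omega$-orthogonal $L^\omega$.
\item Every $U\in\cP$ is of type $v$, and $U\otimes_EB\to V$ is an isometric embedding.
\item The chains $U_0\subsetneq\dots\subsetneq U_k$ in $\cP$ correspond bijectively to the orthogonal decompositions
$$
V=\big((U_0\oplus W_1\oplus\dots\oplus W_k)\otimes_EB\big)\oplus W ,
$$
where $U_0$ is an $E$-space of type $v$, the $W_i$ are non-zero totally positive $E$-spaces, and $W$ is a totally positive $B$-space, possibly zero. The correspondence is $U_i=U_0\oplus W_1\oplus\dots\oplus W_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:j}, $Lj$ is Lorentzian and $L^\omega$ is its $h$-orthogonal complement. Since $V_\tau$ has two negative squares, this gives (1).

Let $x\in U$ be negative. By \eqref{eq:j}, $xj$ is negative and $h$-orthogonal to $U$. So $x$ and $xj$ span a negative definite plane, whose complement is positive definite and contains the complement of $x$ in $U$. Hence $U$ is of type $v$. On $U$ we have $\langle\,,\rangle=h$. Thus $U\otimes_EB\to V$ preserves the forms, and it is injective since its source is non-degenerate. This proves (2), and (3) follows by taking orthogonal complements.
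\end{proof}

\subsection{Abelian varieties}\label{subsect:av}

By an \emph{$E$-abelian variety} we mean a complex abelian variety $A$ up to isogeny, with an action of $E$ and a quasi-polarization whose Rosati involution induces complex conjugation on $E$. Isomorphisms are $E$-linear quasi-isogenies which preserve the quasi-polarizations exactly.

Fix a CM type $\Phi$ containing $\tau$, and a polarized abelian variety $A_0$ with complex multiplication by $\mathcal O_E$ of type $\Phi$. As in \cite{KR} and \cite{RSZ}, put
\begin{equation}\label{eq:U}
U(A)=\Hom_E\big(H_1(A_0,\Q),H_1(A,\Q)\big),\qquad h(x,y)=x^*\circ y\in E ,
\end{equation}
where $x^*$ is the adjoint of $x$ for the Riemann forms. The same formulas, with rational Tate modules and Weil pairings, give the Hermitian space $U(A)_f$.

We recover $H_1(A,\Q)=U(A)\otimes_EH_1(A_0,\Q)$ and its Riemann form from $U(A)$. An $E$-linear complex structure on $H_1(A,\R)$ which is polarized by this form amounts to an orthogonal decomposition
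$$
U(A)\otimes_{E,\varphi}\C=U_\varphi^+\oplus U_\varphi^-\qquad(\varphi\in\Phi)
$$
into a positive and a negative definite part. Here the complex structure is $\pm$ that of $A_0$ on $U_\varphi^\pm$. The multiplicities of $\varphi$ and $\bar\varphi$ in $\Lie A$ are $\dim U_\varphi^+$ and $\dim U_\varphi^-$.

We say that $A$ is \emph{of type $(r,\tau)$} if
$$
[\Lie A]=r[\Lie A_0]-[\tau]+[\bar\tau]
$$
as representations of $E$. In this case $U(A)$ is of type $v$, and $z(A)=U_\tau^-$ is a point of $D(U(A))$. By Riemann's theorem, $A\mapsto(U(A),z(A))$ is an equivalence from the groupoid of $E$-abelian varieties of type $(r,\tau)$ to that of pairs $(U,z)$, with $U$ of type $v$ and dimension $r$, and $z\in D(U)$.

Similarly, a totally positive $E$-space $W$ gives an $E$-abelian variety $W\otimes A_0$ with
\begin{equation}\label{eq:W}
U(W\otimes A_0)=W=\Hom_E(A_0,W\otimes A_0),
\end{equation}
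where the last term consists of quasi-homomorphisms. If $A$ corresponds to $(U,z)$, then $A\times(W\otimes A_0)$ corresponds to $(U\oplus W,z)$.

\subsection{Unitary Shimura varieties}

Let $U$ be an $E$-space of type $v$ and dimension $r$, with unitary group $H$, and put $\bU=U_f$. Let $K_0\subset H(F_f)$ be a sufficiently small compact open subgroup. Consider the moduli problem over $\C$ of $E$-abelian schemes $A$ of type $(r,\tau)$, with a $K_0$-orbit of isometries $\eta_0:U(A)_f\to\bU$. Up to sign conventions, it is the fiber at $A_0$ of the moduli problem in \cite[Section 3.2]{RSZ}.

\begin{proposition}[{\cite[Sections 5 and 8]{Kot}, \cite[Section 3.2]{RSZ}}]\label{prop:M}
This moduli problem is represented by a smooth projective scheme $\cM=\cM(A_0,\tau,\bU,K_0)$ over $\C$. The map $A\mapsto(U(A),z(A))$ induces an isomorphism of complex manifolds
$$
\cM(\C)\cong H(F)\backslash\big(D(U)\times H(F_f)/K_0\big).
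$$
\end{proposition}

Projectivity holds because $F\ne\Q$. For $r=1$, the scheme $\cM$ is a finite set.

\section{The poset of indefinite isotropic subspaces}\label{sect:poset}

A \emph{local system} $\cF$ on $\cP$ consists of sets $\cF(U)$ and bijections $\cF(U)\to\cF(U')$ for $U\subset U'$, compatible with composition. Local systems are the same as covering spaces of the order complex. Since $\cP$ is not empty, Theorem \ref{main3} says exactly that every local system is constant. We fix $\cF$ for the rest of this section.

\subsection{Transport between negative lines}

Put $D=D(V)$. Write $V_\tau=V^+\oplus V^-$ with $V^+$ positive definite and $V^-$ its orthogonal complement. Projection to $V^-$ makes $D$ a bundle of balls over $\mathbb P(V^-)\cong\mathbb P^1(\C)$. Hence $D$ is connected and simply connected.

Let $\cN\subset\cP$ be the set of $E$-lines spanned by negative vectors. We view it as a dense subset of $D$. For $x,y\in\cN$, write $x\sim y$ if $\omega(x,y)=0$. In this case $x+y\in\cP$, and we get a bijection
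$$
t_{yx}:\cF(x)\xrightarrow{\ \sim\ }\cF(x+y)\xleftarrow{\ \sim\ }\cF(y).
$$
If $x,y,w\in\cN$ are pairwise related, then $x+y+w\in\cP$, and therefore
\begin{equation}\label{eq:cocycle}
t_{wy}\,t_{yx}=t_{wx}.
\end{equation}
The relation $\sim$ is a closed condition. Our first aim is to extend $t$ to an open set of pairs.

\begin{lemma}\label{lem:neighbors}
Let $x,y\in\cN$, and assume that $x+y$ is Lorentzian. Then
$$
\cN(x,y)=\{z\in\cN\mid z\sim x,\ z\sim y\}
$$
is non-empty, and it is connected as a graph with edges given by $\sim$.
\end{lemma}

\begin{proof}
If $x\sim y$, then $x$ belongs to $\cN(x,y)$ and is related to all its elements. Otherwise, $\omega$ is non-degenerate on $M=(x+y)^\omega$, which has dimension $2n\ge4$. By Lemma \ref{lem:lin}(1), $M$ is Lorentzian. So $D(M)$ is a ball, and $\cN(x,y)$ is dense in it. As the ball is connected, it suffices to show that each $z\in D(M)$ has a neighborhood which meets only one component of the graph.

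The $\omega$-orthogonal of $z$ in $M_\tau$ has dimension at least $3$ and contains $z$. So it contains a negative line $w\ne z$. For $(z',w')$ near $(z,w)$, the $\omega$-orthogonal of $z'+w'$ in $M_\tau$ has codimension $2$ and varies continuously. At $(z,w)$ it contains the negative line $z$. Hence it contains a negative line for all $(z',w')$ in some product neighborhood $O\times O'$ of $(z,w)$.

Fix $w'\in O'\cap\cN(x,y)$. For any $z'\in O\cap\cN(x,y)$, this orthogonal is defined over $E$, so it contains some $u\in\cN(x,y)$. Then $z'\sim u\sim w'$. Thus all of $O\cap\cN(x,y)$ lies in the component of $w'$.
\end{proof}

For $x,y\in\cN$ with $x+y$ Lorentzian, we now define
$$
t_{yx}=t_{yz}\,t_{zx},\qquad z\in\cN(x,y).
$$

\begin{lemma}\label{lem:transport}
The bijection $t_{yx}$ is independent of $z$, it agrees with the previous one when $x\sim y$, and $t_{xy}=t_{yx}^{-1}$. Moreover, \eqref{eq:cocycle} holds for all $x,y,w\in\cN$ such that $x+y+w$ is Lorentzian.
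\end{lemma}

\begin{proof}
Let $z\sim z'$ be in $\cN(x,y)$. Applying \eqref{eq:cocycle} to $x,z,z'$ and to $y,z,z'$, we find
$$
t_{yz'}t_{z'x}=t_{yz'}t_{z'z}t_{zx}=t_{yz}t_{zx}.
$$
So the independence follows from Lemma \ref{lem:neighbors}. If $x\sim y$ we may take $z=x$, and the formula for the inverse is clear. If $x+y+w$ is Lorentzian, then Lemma \ref{lem:lin}(1) gives $z\in\cN$ related to all of $x,y,w$. Computing the three bijections with this $z$ gives \eqref{eq:cocycle}.
\end{proof}

\subsection{An open covering of $D$}

For $x\in D$, put
$$
O_x=\{y\in D\mid y\ne x\text{ and }x+y\text{ is Lorentzian}\}.
$$
This is an open subset of $D$. If $e$ spans $x$, then $O_x$ consists of the lines $\C(e+p)$ with
$$
h(e,p)=0,\qquad 0<h(p,p)<-h(e,e).
$$
The $h$-orthogonal complement of $e$ has signature $(2n,1)$, so the set of such $p$ is non-empty and connected. Hence $O_x$ is non-empty and connected. For every $y\in D$, the set $O_y$ contains some $x\in\cN$, and then $y\in O_x$. So the sets $O_x$ with $x\in\cN$ cover $D$.

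\begin{lemma}\label{lem:const}
Let $x,x'\in\cN$. There is a unique locally constant function $g_{x'x}$ on $O_x\cap O_{x'}$, with values in the bijections $\cF(x)\to\cF(x')$, such that
$$
g_{x'x}(y)=t_{x'y}\,t_{yx}\qquad\text{for all }y\in\cN\cap O_x\cap O_{x'}.
$$
\end{lemma}

\begin{proof}
Let $y\in O_x\cap O_{x'}$ be arbitrary. Since $\cN$ is dense, we have to show that $t_{x'y'}t_{y'x}$ is the same for all $y'\in\cN$ near $y$.

The $h$-orthogonal complement of $y$ contains a positive definite subspace of dimension $2n>2$. So there is a positive vector $p$ which is $h$-orthogonal to $y$, $x$ and $x'$. Choose a negative line $w\ne y$ in $y+\C p$. Then
$$
x+y+w=(x+y)\oplus\C p\qquad\text{and}\qquad x'+y+w=(x'+y)\oplus\C p
$$
are Lorentzian of dimension $3$. This is an open condition on $(y,w)$. Hence we can fix $w'\in\cN$ near $w$ such that $x+y'+w'$ and $x'+y'+w'$ are Lorentzian for all $y'\in\cN$ near $y$. By Lemma \ref{lem:transport},
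$$
t_{x'y'}\,t_{y'x}=t_{x'w'}\,t_{w'y'}\,t_{y'w'}\,t_{w'x}=t_{x'w'}\,t_{w'x},
$$
which does not depend on $y'$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

\begin{proof}[Proof of Theorem \ref{main3}]
The identity $g_{x''x'}g_{x'x}=g_{x''x}$ holds at the points of $\cN$ in $O_x\cap O_{x'}\cap O_{x''}$, and hence on the whole intersection. So the spaces $O_x\times\cF(x)$, for $x\in\cN$, glue to a covering space of $D$. Since $D$ is connected and simply connected, this covering is isomorphic to $D\times\Sigma$ for a set $\Sigma$. Each $O_x$ is connected, so we obtain bijections $c_x:\cF(x)\to\Sigma$ with
$$
c_{x'}\,g_{x'x}(y)=c_x\qquad(y\in O_x\cap O_{x'}).
$$
Suppose that $x\sim x'$ and $x\ne x'$. Choose a third line $y\in\cN$ in the plane $x+x'$, which is Lorentzian by Lemma \ref{lem:lin}(2). Then $y\in O_x\cap O_{x'}$, and $g_{x'x}(y)=t_{x'x}$ by \eqref{eq:cocycle}. Therefore
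\begin{equation}\label{eq:triv}
c_{x'}\,t_{x'x}=c_x .
\end{equation}
For $U\in\cP$, choose $x\in\cN$ contained in $U$, and let $c_U$ be the composite $\cF(U)\cong\cF(x)\to\Sigma$. Any two choices of $x$ are related, so $c_U$ is well defined by \eqref{eq:triv}. The $c_U$ are compatible with inclusions. Thus $\cF$ is constant.
\end{proof}

\section{The moduli space $\cS_\bullet$}\label{sect:moduli}

In this section we build a semi-simplicial scheme out of the ball quotients attached to $\cP$, and we determine its finite coverings.

\subsection{Definition and uniformization}

Let $K\subset\Sp(\bV)$ be a compact open subgroup such that $\Gamma=\Gamma_v(K)$ is torsion-free.

\begin{definition}\label{def:S}
For $k\ge0$, let $\cS_k=\cS_k(A_0,\tau,K)$ be the set of isomorphism classes of tuples $(A,W_1,\dots,W_k,W,K\eta)$, where
\begin{enumerate}
\item $A$ is an $E$-abelian variety of type $(r,\tau)$ for some $r\ge1$;
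\item $W_1,\dots,W_k$ are non-zero totally positive Hermitian spaces over $E$;
\item $W$ is a totally positive Hermitian space over $B$, possibly zero;
\item $K\eta$ is a $K$-orbit of $B_f$-linear isometries
$$
\eta:\Big(\big((U(A)\oplus W_1\oplus\dots\oplus W_k)\otimes_EB\big)\oplus W\Big)_f\xrightarrow{\ \sim\ }\bV .
$$
\end{enumerate}
An isomorphism of tuples consists of an isomorphism of the $E$-abelian varieties and of isometries of the spaces in (2) and (3), compatible with the orbits in (4).
\end{definition}

We abbreviate such a tuple as $(A,W_\bullet,K\eta)$. For $k\ge1$ there are face maps $d_i:\cS_k\to\cS_{k-1}$, which keep $K\eta$ unchanged:
\begin{itemize}
\item $d_0$ replaces $A$ and $W_1$ by $A\times(W_1\otimes A_0)$;
\item $d_i$ replaces $W_i$ and $W_{i+1}$ by $W_i\oplus W_{i+1}$, for $0<i<k$;
\item $d_k$ replaces $W_k$ and $W$ by $(W_k\otimes_EB)\oplus W$.
\end{itemize}
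On the other hand, consider the complex manifolds
$$
Y_k=\coprod_{U_0\subsetneq\dots\subsetneq U_k}D(U_0),
$$
where the union is over chains in $\cP$. The $i$-th face map omits $U_i$. On the balls, it is the inclusion $D(U_0)\subset D(U_1)$ if $i=0$, and the identity otherwise.

The group $\Gamma$ acts on $Y_\bullet$. Each ball $D(U_0)$ embeds as a closed subset of quaternionic hyperbolic space, on which $\Gamma$ acts freely and properly discontinuously. So the action on each $Y_k$ is free and properly discontinuous.

\begin{proposition}\label{prop:unif}
There are bijections $\cS_k\cong\Gamma\backslash Y_k$ which commute with the face maps.
\end{proposition}

\begin{proof}
Given a tuple, choose an isometry from the $B$-space in Definition \ref{def:S}(4) to $V$. It exists by Lemma \ref{lem:hasse}. By Lemma \ref{lem:lin}(3) we obtain a chain in $\cP$ with $U_0=U(A)$. Together with $z(A)$ this is a point $y\in Y_k$, and $\eta$ becomes an element of $\Sp(\bV)$. Another choice of isometry replaces $(y,K\eta)$ by $(\gamma y,K\eta\gamma^{-1})$ with $\gamma\in G_v(F)$. By the equivalence in Section \ref{subsect:av}, this gives a bijection
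$$
\cS_k\cong G_v(F)\backslash\big(Y_k\times(K\backslash\Sp(\bV))\big),
$$
which is compatible with the face maps. Strong approximation (\cite[Theorem 7.12]{PlR}) gives $\Sp(\bV)=K\,G_v(F)$. So the right hand side is $\Gamma\backslash Y_k$.
\end{proof}

We give $\cS_k$ the structure of a complex manifold by this proposition. It may have infinitely many components.

\subsection{Algebraic structure}\label{subsect:charts}

Let $s=(A,W_\bullet,K\eta)\in\cS_k$, and put $\bU=U(A)_f$. The unitary group of $\bU$ acts on the source of $\eta$, trivially on the summands coming from $W_\bullet$. Choose a sufficiently small compact open subgroup $K_0$ of it with $\eta K_0\eta^{-1}\subset K$. We get a map
\begin{equation}\label{eq:chart}
\begin{aligned}
\pi_s:\cM(A_0,\tau,\bU,K_0)(\C)&\longrightarrow\cS_k,\\
(A',K_0\eta_0)&\longmapsto\big(A',W_\bullet,K\eta\circ(\eta_0\oplus\mathrm{id})\big),
\end{aligned}
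\end{equation}
where $\eta_0$ is extended $B$-linearly. Its image contains $s$.

\begin{lemma}\label{lem:alg}
Every component of $\cS_k$ is a smooth projective variety. The face maps are algebraic, and the maps $\pi_s$ are algebraic and \'etale.
\end{lemma}

\begin{proof}
In the uniformizations of Propositions \ref{prop:M} and \ref{prop:unif}, the map $\pi_s$ is induced on each component by an isometry of balls coming from an isometry of Hermitian spaces. So it is locally biholomorphic. Its source is compact, so its image is a union of compact components. Hence every component of $\cS_k$ is a compact quotient of a ball by a group acting freely, and it is projective by Kodaira's embedding theorem. The maps in question are holomorphic, so they are algebraic by Chow's theorem.
\end{proof}

\subsection{Finite coverings}

A \emph{finite covering} of a semi-simplicial manifold $X_\bullet$ is a covering space $\mathcal E\to X_0$ with finite fibers, together with an isomorphism $d_1^*\mathcal E\cong d_0^*\mathcal E$ over $X_1$ which satisfies the cocycle condition over $X_2$. If a group $\Delta$ acts on $X_\bullet$, we write $\Cov_\Delta(X_\bullet)$ for the category of $\Delta$-equivariant finite coverings.

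Now let $K\subset\Sp(\bV)$ be any compact open subgroup. Choose an open normal subgroup $K_1\subset K$ with $\Gamma_v(K_1)$ torsion-free, and write $\cS_\bullet(K_1)=\cS_\bullet(A_0,\tau,K_1)$. The finite group $\Delta=K/K_1$ acts on $\cS_\bullet(K_1)$ by $K_1\eta\mapsto K_1g\eta$ for $g\in K$.

Let $T$ be a finite set with a continuous action of $K$. Choose an open normal subgroup $K_2\subset K$ which is contained in $K_1$ and acts trivially on $T$. Then
\begin{equation}\label{eq:ET}
\mathcal E_T=K_1\backslash\big(\cS_\bullet(K_2)\times T\big)
\end{equation}
is an object of $\Cov_\Delta(\cS_\bullet(K_1))$, independent of $K_2$.

\begin{proposition}\label{prop:cov}
The category $\Cov_\Delta(\cS_\bullet(K_1))$ is equivalent to the category of finite $\Gamma_v(K)$-sets. Under this equivalence, the functor $T\mapsto\mathcal E_T$ is restriction from $K$ to $\Gamma_v(K)$.
\end{proposition}

\begin{proof}
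Put $\Gamma=\Gamma_v(K)$ and $\Gamma_i=\Gamma_v(K_i)$. By strong approximation, $K/K_i=\Gamma/\Gamma_i$. For $\gamma\in\Gamma$, the pairs $(y,K_i\gamma)$ and $(\gamma y,K_i)$ define the same point of $\cS_\bullet(K_i)$. So the action of $K/K_i$ on $\cS_\bullet(K_i)=\Gamma_i\backslash Y_\bullet$ is induced by the action of $\Gamma$ on $Y_\bullet$. Since $\Gamma_1$ acts freely and properly discontinuously, pullback gives an equivalence
$$
\Cov_\Delta(\cS_\bullet(K_1))\simeq\Cov_\Gamma(Y_\bullet).
$$
It sends $\mathcal E_T$ to $Y_\bullet\times T$ with the diagonal action.

Since balls are contractible, a finite covering of $Y_0$ has the form $\coprod_UD(U)\times\cF(U)$ for finite sets $\cF(U)$. An isomorphism over $Y_1$ is a collection of bijections $\cF(U_0)\to\cF(U_1)$ for $U_0\subsetneq U_1$, and the cocycle condition says that they are compatible with composition. So finite coverings of $Y_\bullet$ are the same as local systems of finite sets on $\cP$. By Theorem \ref{main3}, the functor $\Sigma\mapsto Y_\bullet\times\Sigma$ is an equivalence from finite sets to finite coverings of $Y_\bullet$. In particular, a $\Gamma$-equivariant structure on $Y_\bullet\times\Sigma$ is the same as an action of $\Gamma$ on $\Sigma$.
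\end{proof}

\section{Galois conjugation}\label{sect:conj}

Let $v'$ be another real place of $F$. Choose $\sigma\in\mathrm{Aut}(\C)$ such that $\sigma\tau$ extends $v'$. For a $\C$-scheme $X$, write $\sigma X=X\times_{\C,\sigma}\C$. There is a natural bijection $X(\C)\to(\sigma X)(\C)$, which is not continuous in general.

The abelian variety $\sigma A_0$ has CM type $\sigma\Phi$, which contains $\sigma\tau$. So the previous sections apply to $(v',\sigma\tau,\sigma A_0)$ in place of $(v,\tau,A_0)$, with the same adelic space $\bV$. Assume for the moment that $\Gamma_v(K)$ and $\Gamma_{v'}(K)$ are torsion-free, and put
$$
\cS_\bullet=\cS_\bullet(A_0,\tau,K),\qquad\cS'_\bullet=\cS_\bullet(\sigma A_0,\sigma\tau,K).
$$

If $A$ is of type $(r,\tau)$ relative to $A_0$, then $\sigma A$ is of type $(r,\sigma\tau)$ relative to $\sigma A_0$. We form $U(\sigma A)$ using $\sigma A_0$. The automorphism $\sigma$ identifies the Tate modules of $A_0$ and $A$ with those of $\sigma A_0$ and $\sigma A$. It multiplies both Weil pairings by the cyclotomic character, so it preserves adjoints. By \eqref{eq:U}, we get an isometry
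$$
\theta_A:U(\sigma A)_f\xrightarrow{\ \sim\ }U(A)_f ,
$$
which is functorial in $A$ and compatible with products. Define
\begin{equation}\label{eq:c}
\begin{aligned}
c:(\sigma\cS_k)(\C)=\cS_k(\C)&\longrightarrow\cS'_k(\C),\\
(A,W_\bullet,K\eta)&\longmapsto\big(\sigma A,W_\bullet,K\eta\circ(\theta_A\oplus\mathrm{id})\big).
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:conj}
The map $c$ is an isomorphism $\sigma\cS_\bullet\cong\cS'_\bullet$ of semi-simplicial complex manifolds. It commutes with change of level, and with the action of the normalizer of $K$ on level structures.
\end{proposition}

\begin{proof}
The same construction for $\sigma^{-1}$ gives an inverse, so $c$ is bijective. The last assertion is clear from \eqref{eq:c}, and so is the compatibility with $d_i$ for $i>0$.

For $d_0$, recall from \eqref{eq:W} that the elements of $W_1$ are quasi-homomorphisms $A_0\to W_1\otimes A_0$. Conjugating them gives an isomorphism $\sigma(W_1\otimes A_0)\cong W_1\otimes\sigma A_0$, under which $\theta_{W_1\otimes A_0}$ is the identity of $W_{1,f}$. Hence $c\,d_0=d_0\,c$.

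It remains to show that $c$ is locally biholomorphic. Let $s\in\cS_k$, and choose $\bU$, $K_0$ and $\pi_s$ as in Section \ref{subsect:charts}. Conjugating the moduli problem gives an isomorphism of schemes
$$
\sigma\cM(A_0,\tau,\bU,K_0)\cong\cM(\sigma A_0,\sigma\tau,\bU,K_0),
$$
which is $(A',K_0\eta_0)\mapsto(\sigma A',K_0\eta_0\theta_{A'})$ on points. Identify $U(\sigma A)_f$ with $\bU$ by $\theta_A$. Comparing \eqref{eq:chart} with \eqref{eq:c}, we see that under this isomorphism
$$
c\circ\sigma\pi_s=\pi_{c(s)} .
$$
By Lemma \ref{lem:alg}, both $\sigma\pi_s$ and $\pi_{c(s)}$ are \'etale morphisms of smooth complex varieties. So they are locally biholomorphic, and the same is true of $c$ on the image of $\sigma\pi_s$. These images cover $\sigma\cS_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $K$ be arbitrary. Choose an open normal subgroup $K_1\subset K$ which is so small that $\Gamma_v(K_1)$ and $\Gamma_{v'}(K_1)$ are torsion-free, and put $\Delta=K/K_1$. The action of $\Delta$ on $\cS_\bullet(K_1)$ is holomorphic, hence algebraic.

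By the Riemann existence theorem (\cite[Expos\'e XII, Th\'eor\`eme 5.1]{SGA}), the finite covering spaces of a complex variety form a category equivalent to that of its finite \'etale covers, compatibly with pullback. We apply this to each component of $\cS_0(K_1)$, $\cS_1(K_1)$ and $\cS_2(K_1)$. Base change by $\sigma$ is an equivalence on finite \'etale covers. Together with Proposition \ref{prop:conj}, this gives equivalences
$$
\Cov_\Delta(\cS_\bullet(K_1))\simeq\Cov_\Delta(\sigma\cS_\bullet(K_1))\simeq\Cov_\Delta(\cS'_\bullet(K_1)).
$$
By the last assertion of Proposition \ref{prop:conj}, they commute with the functors $T\mapsto\mathcal E_T$ in \eqref{eq:ET}.

Now apply Proposition \ref{prop:cov} on both sides. We obtain an equivalence between finite $\Gamma_v(K)$-sets and finite $\Gamma_{v'}(K)$-sets, which commutes with restriction from finite continuous $K$-sets. By the theory of Galois categories (\cite[Expos\'e V]{SGA}), it is induced by an isomorphism $\widehat{\Gamma_v(K)}\cong\widehat{\Gamma_{v'}(K)}$ which commutes with the projections up to an inner automorphism of $K$. The projections are surjective, so we can remove this discrepancy by an inner automorphism of $\widehat{\Gamma_{v'}(K)}$.
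\end{proof}

\section{Failure of profinite rigidity}\label{sect:rigidity}

It remains to distinguish the lattices themselves. We view the real places as embeddings $F\to\R$. For $\gamma\in G_v(F)$, let $\trAd\gamma\in F$ be its trace on the Lie algebra of $G_v$. We use two known results.
\begin{enumerate}
\item[(a)] (Mostow \cite{Mos}) An isomorphism between torsion-free cocompact lattices in $\Sp(n,1)$ is induced by an automorphism of $\Sp(n,1)/\{\pm1\}$.
\item[(b)] (\cite[Lemma 2.6]{PrR}) If $\Lambda$ has finite index in $\Gamma_v(K)$, then the numbers $\trAd\gamma$ with $\gamma\in\Lambda$ generate $F$ over $\Q$.
\end{enumerate}

\begin{lemma}\label{lem:trace}
Let $\Lambda\subset\Gamma_v(K)$ and $\Lambda'\subset\Gamma_{v'}(K)$ be torsion-free subgroups of finite index, and let $\phi:\Lambda\to\Lambda'$ be an isomorphism. Then there is $\alpha\in\mathrm{Aut}(F)$ such that $v=v'\circ\alpha$ and
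$$
\trAd\phi(\gamma)=\alpha(\trAd\gamma)\qquad(\gamma\in\Lambda).
$$
\end{lemma}

\begin{proof}
By (a), we have $v'(\trAd\phi(\gamma))=v(\trAd\gamma)$. By (b), it follows that $v(F)=v'(F)$. Take $\alpha=v'^{-1}\circ v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) We may assume $d\ge3$. Let $F$ be a totally real field of degree $d$ whose Galois closure has group $S_d$, so that $\mathrm{Aut}(F)$ is trivial. Let $B=(-1,-1)_F$, and choose $K$ such that the $d$ lattices $\Gamma_v(K)$ are torsion-free. By Theorem \ref{main1}, their profinite completions are isomorphic. By Lemma \ref{lem:trace}, no two of them have isomorphic subgroups of finite index.

(2) As recalled in the introduction, the given lattice has, after conjugation, a subgroup $\Lambda_1$ of finite index which also has finite index in some $\Gamma_v(K)$, with $F\ne\Q$. Choose a real place $v'\ne v$. After shrinking $K$ and $\Lambda_1$, we may assume that $\Gamma_v(K)$ and $\Gamma_{v'}(K)$ are torsion-free.

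The closure $K_1$ of $\Lambda_1$ in $K$ has finite index, so it is open. Hence for almost all primes $\mathfrak q$ of $F$, the algebra $B$ splits at $\mathfrak q$ and $K_1$ has $\Sp_{2n+2}(\mathcal O_{F,\mathfrak q})$ as a direct factor at $\mathfrak q$. Choose a rational prime $p\nmid2n$ which splits completely in $F$, and such that this holds for all $\mathfrak q\mid p$. Fix one prime $\mathfrak p\mid p$, and put
$$
K_2=\{g\in K_1\mid g_{\mathfrak p}\equiv1\bmod\mathfrak p\},\qquad\Lambda=\Lambda_1\cap K_2 .
$$
Then $\Lambda$ is dense in $K_2$. The isomorphism of Theorem \ref{main1} takes the open subgroup $\widehat\Lambda$ to $\widehat{\Lambda'}$, for a subgroup $\Lambda'\subset\Gamma_{v'}(K)$ of finite index. It commutes with the projections to $K$, so $\Lambda'$ is also dense in $K_2$.

Let $m=\dim G_v$. Every $g\in K_2$ satisfies $\trAd g_{\mathfrak p}\equiv m\bmod\mathfrak p$. For any other prime $\mathfrak q\mid p$, the group $K_2$ contains $\Sp_{2n+2}(\mathcal O_{F,\mathfrak q})$. The element of this group which is $-1$ on a hyperbolic plane and $+1$ on its complement has adjoint trace $m-8n\not\equiv m\bmod\mathfrak q$. So for each of $\Lambda$ and $\Lambda'$, the prime $\mathfrak p$ is the only prime above $p$ modulo which all adjoint traces are congruent to $m$.

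Suppose that $\Lambda\cong\Lambda'$. Then the automorphism $\alpha$ of Lemma \ref{lem:trace} fixes $\mathfrak p$. So it extends to a continuous automorphism of $F_{\mathfrak p}=\Q_p$, and must be the identity. This gives $v=v'$, a contradiction.
\end{proof}

\begin{remark}
For example, let $F=\Q[x]/(x^3-4x+1)$, a totally real cubic field of discriminant $229$, and let $B=(-1,-1)_F$. For every $n\ge2$ and every $K$, the three real places of $F$ give three pairwise non-commensurable lattices in $\Sp(n,1)$ with the same profinite completion.
\end{remark}

\begin{thebibliography}{BMRS20}

\bibitem[Aka12]{Aka}
Menny Aka.
\newblock Arithmetic groups with isomorphic finite quotients.
\newblock {\em J. Algebra}, 352:322--340, 2012.

\bibitem[BGHS03]{BGHS}
Curtis Bennett, Ralf Gramlich, Corneliu Hoffman, and Sergey Shpectorov.
\newblock Curtis--Phan--Tits theory.
\newblock In {\em Groups, Combinatorics and Geometry (Durham, 2001)}, pages 13--29. World Scientific, 2003.

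\bibitem[BMRS20]{BMRS}
Martin Bridson, D.~B. McReynolds, Alan Reid, and Ryan Spitler.
\newblock Absolute profinite rigidity and hyperbolic geometry.
\newblock {\em Ann. of Math.}, 192:679--719, 2020.

\bibitem[Bor84]{Bor}
Mikhail Borovoi.
\newblock Generators and relations in compact Lie groups.
\newblock {\em Funct. Anal. Appl.}, 18:133--135, 1984.

\bibitem[Cor92]{Cor}
Kevin Corlette.
\newblock Archimedean superrigidity and hyperbolic geometry.
\newblock {\em Ann. of Math.}, 135:165--182, 1992.

\bibitem[GS92]{GS}
Mikhail Gromov and Richard Schoen.
\newblock Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one.
\newblock {\em Publ. Math. IH\'ES}, 76:165--246, 1992.

\bibitem[KK23]{KK}
Holger Kammeyer and Steffen Kionke.
\newblock On the profinite rigidity of lattices in higher rank Lie groups.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 174:369--384, 2023.

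\bibitem[Kot92]{Kot}
Robert Kottwitz.
\newblock Points on some Shimura varieties over finite fields.
\newblock {\em J. Amer. Math. Soc.}, 5:373--444, 1992.

\bibitem[KR14]{KR}
Stephen Kudla and Michael Rapoport.
\newblock Special cycles on unitary Shimura varieties II: global theory.
\newblock {\em J. Reine Angew. Math.}, 697:91--157, 2014.

\bibitem[Liu23]{Liu}
Yi Liu.
\newblock Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups.
\newblock {\em Invent. Math.}, 231:741--804, 2023.

\bibitem[Mor15]{Mor}
Dave Witte Morris.
\newblock {\em Introduction to Arithmetic Groups}.
\newblock Deductive Press, 2015.

\bibitem[Mos73]{Mos}
G.~D. Mostow.
\newblock {\em Strong Rigidity of Locally Symmetric Spaces}, volume 78 of {\em Annals of Mathematics Studies}.
\newblock Princeton University Press, 1973.

\bibitem[MS10]{MS}
James Milne and Junecue Suh.
\newblock Nonhomeomorphic conjugates of connected Shimura varieties.
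\newblock {\em Amer. J. Math.}, 132:731--750, 2010.

\bibitem[PR94]{PlR}
Vladimir Platonov and Andrei Rapinchuk.
\newblock {\em Algebraic Groups and Number Theory}.
\newblock Academic Press, 1994.

\bibitem[PR09]{PrR}
Gopal Prasad and Andrei Rapinchuk.
\newblock Weakly commensurable arithmetic groups and isospectral locally symmetric spaces.
\newblock {\em Publ. Math. IH\'ES}, 109:113--184, 2009.

\bibitem[Rei18]{Rei}
Alan Reid.
\newblock Profinite rigidity.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018)}, volume II. World Scientific, 2018.

\bibitem[RSZ20]{RSZ}
Michael Rapoport, Brian Smithling, and Wei Zhang.
\newblock Arithmetic diagonal cycles on unitary Shimura varieties.
\newblock {\em Compos. Math.}, 156:1745--1824, 2020.

\bibitem[Ser64]{Ser}
Jean-Pierre Serre.
\newblock Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes.
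\newblock {\em C. R. Acad. Sci. Paris}, 258:4194--4196, 1964.

\bibitem[SGA1]{SGA}
Alexander Grothendieck.
\newblock {\em Rev\^etements \'etales et groupe fondamental}, volume 224 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1971.

\bibitem[Sim11]{Sim}
Carlos Simpson.
\newblock Local systems on proper algebraic $V$-manifolds.
\newblock {\em Pure Appl. Math. Q.}, 7:1675--1759, 2011.

\bibitem[Sto19]{Sto}
Matthew Stover.
\newblock Lattices in $\mathrm{PU}(n,1)$ that are not profinitely rigid.
\newblock {\em Proc. Amer. Math. Soc.}, 147:5055--5062, 2019.

\end{thebibliography}
\end{document}
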